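\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\trho}{{\tilde\rho}}

\title{Anomalies and topological entanglement entropy in quantum lattice systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Suppose a group acts on a 2d spin system by finite-depth circuits with a nonzero anomaly index in degree-4 cohomology. We prove that every invariant gapped ground state has topological entanglement entropy at least $\log 2$, in the normalization where a topological order of total quantum dimension $\mathcal D$ gives $\log\mathcal D^2$. Nothing is assumed about the state beyond invariance and the spectral gap. The main step does not involve symmetry: we show that a gapped ground state whose topological entanglement entropy is below $\log 2$ is invertible in a coarse sense. We then show that a nonzero anomaly excludes invariant coarsely invertible states. In particular, it excludes invariant invertible states, as conjectured by Kapustin and Xu.
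\end{abstract}

\tableofcontents

\section{Introduction}

An 't Hooft anomaly is a kinematic property of a symmetry, but it is valued mostly for what it says about dynamics. For spin chains the statement is sharp: if the Else--Nayak index \cite{EN} is nonzero, no gapped ground state is invariant \cite{KapSop}. In two dimensions an index with values in $H^4(G,U(1))$ was defined by Kapustin and Xu \cite{KX} and by Kawagoe and Shirley \cite{KawShi}. Here an anomalous symmetry can preserve a gapped ground state, and the expectation is that such a state must be topologically ordered.

Kapustin and Xu outlined why an invariant state cannot be prepared by a finite-depth circuit, and conjectured that it cannot be invertible. Even this conjecture stops short of the expectation. It says what the state is not, and one would like to deduce from it one of the positive signatures of topological order. The difficulty is that the usual derivations of these signatures assume structure, such as anyon string operators or exact entropy identities, which is not known to follow from a gap.

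In this paper we show that the anomaly forces such a signature, namely topological entanglement entropy \cite{KP,LW}. Cut a rectangle $K$ by two horizontal and two vertical lines into nine cells, labeled
$$
\begin{array}{|c|c|c|}\hline D&D&D\\ \hline B&C&B\\ \hline D&D&D\\ \hline\end{array}
$$
or in the same way after a rotation by $90^\circ$. Let $A$ be the complement of $K$. For a pure state $\psi$ put
\begin{equation}\label{eq:kappa}
\kappa(K)=S(BC)+S(CD)-S(B)-S(D)=I(A:C|B),
\end{equation}
where $S$ is the von Neumann entropy. Contributions proportional to boundary lengths cancel in this combination, and for an ideal topological order it equals $\log\mathcal D^2$ \cite{SKK}. Let $L$ be the longer side of $K$. We call $K$ \emph{balanced} if all sides of all nine cells are at least $L^{1/3}$, and we define
$$
\kappa(\psi)=\limsup_{L\to\infty}\ \sup\{\kappa(K): K\text{ is balanced with longer side }L\}.
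$$
The lower bound on the cells makes corrections that are exponentially small in their size disappear in the limit.

\begin{theorem}\label{th:main}
Let a group $G$ act on a 2d spin system by finite-depth circuits, with nonzero anomaly index in $H^4(G,U(1))$. Then every $G$-invariant gapped ground state $\psi$ of a finite-range Hamiltonian has $\kappa(\psi)\ge\log 2$.
\end{theorem}

The group is arbitrary, and translation invariance is not assumed. Trivial states can have a spurious topological entanglement entropy \cite{ZH}, which a circuit removes. The entropy in Theorem \ref{th:main} is not of this kind. Its hypotheses are preserved by conjugation with a circuit, so the bound holds for all circuit images of $\psi$.

Theorem \ref{th:main} is the combination of two results. Both use the notion of a \emph{coarsely invertible} state, defined in Section \ref{sec:states}. Roughly, this is a state whose product with some other pure state can be prepared, with small error in norm, by three layers of gates which subtend small angles as seen from the origin.

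\begin{theorem}\label{th:gap}
A gapped ground state $\psi$ of a finite-range Hamiltonian on a 2d spin system with $\kappa(\psi)<\log2$ is coarsely invertible.
\end{theorem}

\begin{theorem}\label{th:inv}
If the anomaly index of an action of $G$ by circuits is nonzero, no $G$-invariant pure state is coarsely invertible. In particular, no $G$-invariant state is invertible by means of a locally generated automorphism.
\end{theorem}

The last sentence is the conjecture of \cite{KX}. Theorem \ref{th:gap} says that a sufficiently small topological entanglement entropy never signals topological order. The threshold $\log 2$ is the value expected for the semion theory, the smallest nontrivial bosonic topological order.

The closest earlier results are the following. The idea that vanishing topological entanglement entropy implies invertibility goes back to Kitaev. Brand\~ao and Kastoryano \cite{BK} prepare states by a few layers of local channels, assuming that correlations and conditional mutual informations decay, and we use their three-layer scheme. Two-dimensional states obeying exact or relaxed entanglement bootstrap axioms are classified in \cite{KR,Why}. In contrast with these works, we allow a conditional mutual information of order one, and we derive the decoupling and recovery properties from the gap. The lower bounds of \cite{KLLRS,Levin} go in the other direction: they assume that anyons exist and bound the entropy. Our proof of Theorem \ref{th:inv} follows the outline given in \cite{KX} for circuit states, with ideas from \cite{KSY,Sop}. A $K$-theoretic treatment of anomalies and invertible states with strict locality is given in \cite{JST}.

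The number $\log2$ enters through a triangle inequality. If $\kappa(K)<\log 2$, a channel recovers $C$ from $B$ to within a Bures angle smaller than $\pi/4$. Two states which are both this close to the same recovered state cannot be orthogonal. We then use linearity to improve ``not orthogonal'' to ``almost equal''. This is reminiscent of the absence of subfactors of index between 1 and 2 \cite{Jones}.

The paper is organized as follows. Section \ref{sec:states} collects definitions and known facts. Section \ref{sec:dec} shows that the gap and a bound on $\kappa$ decouple a rectangle from distant regions. Section \ref{sec:bridge} constructs a channel which joins two pieces of the ground state. Section \ref{sec:prep} proves Theorem \ref{th:gap}, and Section \ref{sec:anom} proves Theorem \ref{th:inv}. Locally generated automorphisms are treated in the Appendix.

\section{States and channels}\label{sec:states}

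A spin system has a Hilbert space of dimension at most $q$ at each site of $\ZZ^2$. Ancillas are additional finite-dimensional Hilbert spaces attached to sites; their dimensions need not be uniformly bounded. We use the maximum norm on $\ZZ^2$ and write $X^w$ for the set of sites within distance $w$ of $X$. Distances between states are measured in the norm of linear functionals, which is the trace norm for density matrices. Logarithms are natural.

A pure state $\psi$ is \emph{coarsely invertible} if for all $\lambda,\epsilon>0$ and all sufficiently large $R$ there exist ancillas, a pure state $\psi'$ of the ancillas, a pure product state $\omega_0$ and an automorphism $V$ such that
\begin{equation}\label{eq:coarse}
\|\psi\otimes\psi'-\omega_0\circ V\|\le\epsilon .
\end{equation}
Here $V$ must consist of three layers of unitary gates, with disjoint supports in each layer, and a gate whose support contains $x$ must have diameter at most $\lambda\max(R,|x|)$.

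Let $(\cH,\Omega)$ be the GNS representation of a pure state $\psi$. If $X$ is finite or has finite complement, then $\cH=\cH_X\otimes\cH_{X^c}$ and the density matrix $\psi_X$ has finite rank. We will use vectors $\xi\in\cH\otimes\cK$, where $\cK$ is an auxiliary Hilbert space, and write $\xi_X$ for the unnormalized density matrix on $X$. An operator $O:\cH\to\cH\otimes\cK$ is supported on $X$ if it acts as the identity on $\cH_{X^c}$. A channel \emph{ignores} $X$ if it begins by tracing out $X$.

We recall three facts from quantum information theory. The fidelity is $F(\sigma,\sigma')=\|\sqrt\sigma\sqrt{\sigma'}\|_1$.
\begin{enumerate}
\item The Bures angle $\arccos F$ is a metric which does not increase under channels. It tends to zero if and only if the trace distance does. Also $F(\sigma_{XZ},\sigma_X\otimes\sigma_Z)^2\ge e^{-I(X:Z)}$.
\item (Uhlmann) The fidelity is the largest overlap between purifications. In particular, for a unit vector $\xi$ there is an isometry $O$ supported on $X^c$ with $\langle O\Omega,\xi\rangle=F(\xi_X,\psi_X)$.
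\item (Fawzi--Renner \cite{FR}) For any state $\sigma_{ABC}$ of finite-dimensional systems there is a channel $\cR$ from $B$ to $BC$ with
\begin{equation}\label{eq:FR}
F\big(\sigma_{ABC},\cR(\sigma_{AB})\big)^2\ge e^{-I(A:C|B)}.
\end{equation}
\end{enumerate}
The last statement applies to a region $A$ with finite complement, because we may replace $\cH_A$ by the support of $\psi_A$.

A \emph{gapped ground state} is a pure ground state of a uniformly bounded finite-range interaction whose GNS Hamiltonian has kernel $\mathbb C\Omega$ and a gap $\Delta>0$ above it. Let $\tau_t$ be the dynamics. We use two standard estimates \cite{HK,NS}, with positive constants depending only on the Hamiltonian and the gap. By the Lieb--Robinson bound, if $a$ is supported on a finite set $X$, then $\tau_t(a)$ differs from its conditional expectation onto $X^w$ by at most $C|X|\,\|a\|e^{v|t|-cw}$. By exponential clustering, if $a$ and $b$ are supported on sets at distance at least $w$, the smaller of which has $n$ sites, then
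$$
|\psi(ab)-\psi(a)\psi(b)|\le Cn\,\|a\|\|b\|e^{-cw}.
$$
Taking $b=O^*O$ gives
\begin{equation}\label{eq:cluster}
\big\|(O\Omega)_X-\|O\Omega\|^2\psi_X\big\|\le Cn\,\|O\|^2e^{-cw}
\end{equation}
whenever $O$ is supported at distance at least $w$ from $X$.

Finally, we need a remark about infinite systems. Let $\omega$ be a pure state of a tensor product $\cA_1\otimes\cA_2$ of two spin systems, and let $\chi$ be a pure state of $\cA_1$. Then
\begin{equation}\label{eq:pure}
\|\omega|_{\cA_1}-\chi\|\le\epsilon<1\quad\Longrightarrow\quad\|\omega-\chi\otimes\chi'\|\le2\sqrt\epsilon\ \text{ for some pure }\chi'.
\end{equation}
Indeed, $\cA_1$ generates a factor in the GNS representation of $\omega$. States at distance less than 2 are not disjoint, so this factor is of type I and the Hilbert space is $\cH_\chi\otimes\cH'$. Projecting the GNS vector of $\omega$ onto that of $\chi$ gives $\chi'$.

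\section{Decoupling}\label{sec:dec}

In this section and the next two, $\psi$ is a gapped ground state with $\kappa(\psi)<\log2$. We fix $\kappa_0<\log 2$ such that $\kappa(K)\le\kappa_0$ for all sufficiently large balanced $K$. The scale $\ell$ is large, and a length is \emph{of order} $\ell$ if it lies between two fixed positive multiples of $\ell$. Constants may depend on these multiples and on $\psi$, but not on $\ell$ or on the position in the lattice.

Clustering controls products of two observables. It does not by itself control a joint observable of two large regions. The following lemma does.

\begin{lemma}\label{lem:dec}
Let $X$ be a rectangle with sides of order $\ell$, let $w$ be of order $\ell$, and let $Z$ be the complement of $X^w$. Then
\begin{equation}\label{eq:dec}
\|\psi_{XZ}-\psi_X\otimes\psi_Z\|\le e^{-c\ell}.
\end{equation}
There is a channel on $X^w$ which ignores $X$ and changes $\psi$ by at most $e^{-c\ell}$.
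\end{lemma}

\begin{proof}
We first bound the mutual information. Let $r=\lceil C\ell^{1/3}\rceil$, with $C$ large enough that the partitions below are balanced.

Consider a vertical rectangle $Y$ of width $r$ and height of order $\ell$, and a region $Z'$ disjoint from $Y^r$. Write $Y$ as the union of its two $r\times r$ end squares, together called $Y_0$, and the middle part $Y_1$. Adding a column of width $r$ on each side gives a balanced partition with $B=Y_0$ and $C=Y_1$. Therefore
$$
I(Y:Z')=I(Y_0:Z')+I(Y_1:Z'|Y_0)\le 4r^2\log q+\kappa_0 .
$$
Now let $Y_\pm$ be the leftmost and rightmost $r$ columns of $X$, and let $X'$ be the rest of $X$. Adding rows of height $r$ above and below $X$ gives a balanced partition with $B=Y_-Y_+$ and $C=X'$. Hence
\begin{equation}\label{eq:MI}
I(X:Z)\le I(Y_-:Z)+I(Y_+:ZY_-)+I(X':Z|Y_-Y_+)=O(\ell^{2/3}).
\end{equation}

Next we use the gap to turn this weak bound into \eqref{eq:dec}. The use of a filter to amplify a small overlap goes back to \cite{Hastings}. Put $X_1=X^{2w/5}$, let $Z_1$ be the complement of $X^{3w/5}$, and let $N$ be the ring between them. By \eqref{eq:MI}, $I:=I(X_1:Z_1)=O(\ell^{2/3})$. Uhlmann's theorem gives an isometry $W:\cH_N\to\cK_1\otimes\cK_2$ such that $W\Omega$ has overlap at least $e^{-I/2}$ with a product vector for the cut $X_1\cK_1|\cK_2Z_1$. The density matrix of $W\Omega$ on $X_1\cK_1$ thus has an eigenvalue at least $e^{-I}$, and its purity $a$ is at least $e^{-2I}$.

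Take two copies of the system. Then $\Phi=\Omega\otimes\Omega$ is a gapped ground state of the sum $H$ of the two Hamiltonians. Let $U$ swap the two copies of $X_1$. The purity is the expectation of the swap on $X_1\cK_1$, so
$$
\langle\Phi,UM\Phi\rangle=a\ge e^{-2I},
$$
where $M=(W\otimes W)^*\,{\rm Swap}_{\cK_1}(W\otimes W)$ is a contraction supported on $N$. Let $g$ be the centered Gaussian density of variance $\ell$. By the gap,
\begin{equation}\label{eq:filter}
\Big\|\int g(t)\,\tau_t(UM)\Phi\,dt-a\Phi\Big\|\le e^{-\Delta^2\ell/2}.
\end{equation}

Write $\tau_t(UM)=UJ_t\,\tau_t(M)$ with $J_t=U\tau_t(U)$. Then
$$
\frac{dJ_t}{dt}=iJ_t\,\tau_t(UHU-H),\qquad J_0=1 .
$$
Each term of $H$ inside or outside $X_1$ commutes with $U$. So $UHU-H$ has norm $O(\ell)$ and is supported within a bounded distance of the boundary of $X_1$. Choose a small constant $b>0$. For $|t|\le b\ell$, the Lieb--Robinson bound shows that $J_t\tau_t(M)$ is within $e^{-c\ell}$ of a contraction supported on $N^{w/5}$. The remaining times have Gaussian weight at most $e^{-c\ell}$. Thus \eqref{eq:filter} and $U^2=1$ give a contraction $P$ supported on $N^{w/5}$ with
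$$
\|U\Phi-a^{-1}P\Phi\|\le a^{-1}e^{-c\ell}.
$$

The ring $N^{w/5}$ is at a distance of order $\ell$ from $X\cup Z$, and $a^{-1}=e^{O(\ell^{2/3})}$. By \eqref{eq:cluster} for the doubled system, $U\Phi$ and $\Phi$ have the same density matrix on $X\cup Z$ up to $e^{-c\ell}$, with a smaller $c$. On the first copy these density matrices are $\psi_X\otimes\psi_Z$ and $\psi_{XZ}$. This proves \eqref{eq:dec}.

Finally, \eqref{eq:dec} and Uhlmann's theorem give an isometry $W'$ from the ring $X^w\setminus X$ to some $\cK_1\otimes\cK_2$ such that $W'\Omega$ is exponentially close to a product $\phi_{X\cK_1}\otimes\phi_{\cK_2Z}$. The required channel discards $X$, applies $W'$, replaces $\cK_1$ by a fresh copy of $\phi_{X\cK_1}$, and inverts $W'$ on its range.
\end{proof}

\section{Bridges}\label{sec:bridge}

So far we have used only that $\kappa(\psi)$ is finite. The next lemma uses the threshold.

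\begin{lemma}\label{lem:bridge}
Let $E$ be a rectangle cut by two vertical lines into $B_-,C,B_+$, all with sides of order $\ell$. Let $\Gamma$ be the set of sites within distance $\ell^{2/3}$ of the top or bottom side of $E$. There is a channel on $E$ which ignores $C$ and changes the restriction of $\psi$ to the complement of $\Gamma$ by $O(\ell^{-1/5})$. The same holds with the two directions exchanged.
\end{lemma}

The channel rebuilds $C$ from its two ends. The point of the lemma is that the result is correct even for observables which run along the bridge and close up into a loop far away. In a state with anyons this would fail, because the rebuilt loop could enclose a nontrivial charge.

\begin{proof}
\emph{A channel which is correct locally.} Choose coordinates so that $C=\{|x|\le a,\ |y|\le h\}$, and let $B_t=\{a<|x|\le t,\ |y|\le h\}$. Put $w=\lfloor\ell^{1/2}\rfloor$ and $t_k=a+4kw$. We can choose $n$ of order $\ell^{1/2}$ with $B_{t_n}\subset E$. The chain rule gives
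$$
\sum_{k=1}^{n-1}I(C:B_{t_{k+1}}\setminus B_{t_k}\,|\,B_{t_k})=I(C:B_{t_n}\setminus B_{t_1}\,|\,B_{t_1})\le\kappa_0 .
$$
For the inequality, add rows of height $w$ above and below $B_{t_1}C$ to get a balanced partition. So one term of the sum, say the one with $t_k=t$, is $O(\ell^{-1/2})$. Our channel discards $C$ and applies the corresponding recovery map \eqref{eq:FR} from $B_t$ to $B_tC$.

Let $W$ be a Stinespring isometry for this channel, and put $\xi=W\Omega$. Thus $W$ is supported on $B_tC$. On the larger rectangle $Y=B_{t+4w}C$, the fidelity of $\xi$ with $\psi$ is $1-O(\ell^{-1/2})$. By Uhlmann's theorem there is an isometry $W'$ supported on $Y^c$ such that
\begin{equation}\label{eq:two}
\xi=W\Omega,\qquad \|\xi-W'\Omega\|=O(\ell^{-1/4}).
\end{equation}
We will show that $\xi$ can also be created by an operator supported near the top and bottom sides of $Y$.

\emph{Locally correct states are not orthogonal to $\psi$.} For $1\le j=O(\log\ell)$, put $y_j=h-2jw$ and define
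\begin{align*}
\Gamma_j&=\{|x|\le t+4w+2jw,\ \ y_j<|y|\le h+2jw\},\qquad Z_j=\Gamma_j^{\,c},\\
K_j&=\{|x|\le t+2w,\ \ |y|\le y_j+w\},\\
C_j&=\{|x|\le t+w,\ \ |y|\le y_j\}.
\end{align*}
The rectangle $K_j$ has a balanced partition with center $C_j$, middle row $K_j\cap Z_j$, and $D=K_j\cap\Gamma_j$. We claim that there is a constant $c_1>0$ with the following property. If a unit vector $\zeta$ has density matrices within $o(1)$ of those of $\psi$ both on $K_j$ and on $Z_j\setminus C_j$, then
\begin{equation}\label{eq:overlap}
F(\zeta_{Z_j},\psi_{Z_j})\ge c_1 .
\end{equation}

Let $\cR$ be the recovery map \eqref{eq:FR} for the partition of $K_j$. Define $\theta$ by $\cos^2\theta=e^{-\kappa_0}$, so that $\theta<\pi/4$. The Bures angle between $\psi_{ABC}$ and $\cR(\psi_{AB})$ is at most $\theta$, and this remains true after any channel is applied to $A=K_j^c$. Tracing out $A\cap\Gamma_j$ shows that $\psi_{Z_j}$ is within angle $\theta$ of $\cR(\psi_{Z_j\setminus C_j})$.

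Since $\zeta$ is close to $\psi$ on $K_j$, it is within $o(1)$ of a vector obtained from $\Omega$ by an isometry on $A$. Hence $\zeta_{Z_j}$ is within angle $\theta+o(1)$ of $\cR(\zeta_{Z_j\setminus C_j})$. The two inputs of $\cR$ differ by $o(1)$. So the angle between $\zeta_{Z_j}$ and $\psi_{Z_j}$ is at most $2\theta+o(1)$, which stays below $\pi/2$. This proves \eqref{eq:overlap} with $c_1=\frac12\cos2\theta$.

\emph{Removing the remainder.} We construct isometries $O_i$ supported on $\Gamma_i$ and numbers $a_i\in[0,1]$, and put
$$
\xi_j=\xi-\sum_{i<j}a_iO_i\Omega .
$$
Suppose $\xi_j$ has been constructed and $\ell^{-1/5}<\|\xi_j\|\le1$. By \eqref{eq:two} we have two descriptions of it:
$$
\xi_j=\Big(W-\sum_{i<j}a_iO_i\Big)\Omega,\qquad
\xi_j=\Big(W'-\sum_{i<j}a_iO_i\Big)\Omega+O(\ell^{-1/4}).
$$
Both operators in parentheses have norm at most $j$. The first is supported at distance at least $w$ from $Z_j\setminus C_j$, and the second at distance at least $w$ from $K_j$. By \eqref{eq:cluster}, the unit vector $\zeta=\xi_j/\|\xi_j\|$ is within $O(\ell^{-1/20})$ of $\psi$ on both of these regions.

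By \eqref{eq:overlap} and Uhlmann's theorem, there is an isometry $O_j$ supported on $\Gamma_j$ with $a_j:=\langle O_j\Omega,\xi_j\rangle\ge c_1\|\xi_j\|$. Then
$$
\|\xi_{j+1}\|^2\le(1-c_1^2)\|\xi_j\|^2 .
$$
The construction therefore reaches $\|\xi_j\|\le\ell^{-1/5}$ for some $j=O(\log\ell)$. At that point $\xi$ is within $\ell^{-1/5}$ of $O\Omega$, where $O$ is supported on $\Gamma_{j-1}$ and $\|O\|\le j$. One more application of \eqref{eq:cluster} gives $\|\xi_{Z_j}-\psi_{Z_j}\|=O(\ell^{-1/5})$. Since $jw=O(\ell^{1/2}\log\ell)$, we have $\Gamma_j\subset\Gamma$.
\end{proof}

\section{Preparing the state}\label{sec:prep}

We now prove Theorem \ref{th:gap}. Fix a large even integer $m$. Tile $[-R,R]^2$ by squares of side $R/m$. For each $n\ge0$, tile the region $2^nR\le|x|\le2^{n+1}R$ by squares of side $2^{n+1}R/m$. The corners of the tiles are called vertices, and the segments of tile boundaries between consecutive vertices are called edges. Let $\ell_T$ be the side of a tile $T$, let $\ell_e$ be the length of an edge $e$, and let $\ell_v$ be the smallest side of a tile containing the vertex $v$. For incident objects these lengths differ by a factor of at most 2. There are $O(m^2)$ tiles of each size, so
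\begin{equation}\label{eq:sum}
\sum_T\ell_T^{-1/5}=O\big(m^2(R/m)^{-1/5}\big),
\end{equation}
and likewise for edges and vertices. For fixed $m$ this tends to zero as $R\to\infty$.

We use three families of regions.
\begin{itemize}
\item $Q_v$ is the square centered at $v$ with half-side $\ell_v/5$.
\item For an edge $e$ from $v$ to $v'$, $E_e$ is the rectangle of half-width $\ell_e/100$ around $e$, beginning at distance $\ell_v/10$ from $v$ and ending at distance $\ell_{v'}/10$ from $v'$. Its parts inside $Q_v$ and $Q_{v'}$ play the role of $B_\pm$, and the rest plays the role of $C$.
\item $T^\circ$ is the tile $T$ with a margin of width $\ell_T/1000$ removed.
\end{itemize}
Within each family, the regions are separated by distances of the order of their size. Let $\Sigma$ be the complement of all the $T^\circ$. It is covered by the $Q_v$ and the $E_e$. For large $R$, the set $\Gamma$ which Lemma \ref{lem:bridge} attaches to $E_e$ meets neither $\Sigma$ nor any other $E_{e'}$.

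The preparation has three layers. First, prepare $\psi_{Q_v}$ independently on each $Q_v$, and any product state elsewhere. Call the result $\sigma$. Second, apply the channel of Lemma \ref{lem:bridge} to each $E_e$. Third, apply the channel of Lemma \ref{lem:dec} to each $T^\circ$, with $w=\ell_T/2000$.

Let $\Lambda_2$ and $\Lambda_3$ be the last two layers in the Heisenberg picture, and let $a$ be a local observable with $\|a\|\le1$. Because of what the channels ignore, $\Lambda_3(a)$ is supported on $\Sigma$, and $\Lambda_2\Lambda_3(a)$ is supported on $\bigcup_vQ_v$. We compare the four numbers
$$
\sigma(\Lambda_2\Lambda_3a),\qquad\psi(\Lambda_2\Lambda_3a),\qquad\psi(\Lambda_3a),\qquad\psi(a).
$$
For the first pair, apply \eqref{eq:dec} to the squares $Q_v$ one at a time. For the second pair, remove the bridge channels one at a time. The observable seen by the channel on $E_e$ is supported on $\Sigma$ and the other rectangles $E_{e'}$, so Lemma \ref{lem:bridge} applies. For the third pair, remove the channels of Lemma \ref{lem:dec} one at a time. In each case the errors add, and the total is bounded by a constant times \eqref{eq:sum}, uniformly in $a$.

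Each channel is a unitary gate acting on its region and on a local ancilla in a pure state. We thus obtain a pure state $\omega_0\circ V$ whose restriction to the original system tends to $\psi$ in norm as $R\to\infty$. By \eqref{eq:pure}, it satisfies \eqref{eq:coarse}. A gate containing $x$ has diameter $O(\max(R,|x|)/m)$, and $m$ is arbitrary. This proves Theorem \ref{th:gap}.

\section{The anomaly of a coarsely invertible state}\label{sec:anom}

\subsection{The index}

We recall the definition from Sections 3 and 4 of \cite{KX}. A QCA is an automorphism of bounded range, and we write ${}^\nu\!\beta=\nu\beta\nu^{-1}$. Let $\rho_0$ be an action of $G$ by finite-depth circuits. Choose truncations $\trho(g)$ to the lower half-plane. They agree with $\rho_0(g)$ far enough below the horizontal axis and act trivially far enough above it. Then
$$
\mu(g,h)=\trho(g)\trho(h)\trho(gh)^{-1}
$$
is a QCA on a strip around the axis. The index is defined when the truncations can be chosen so that every $\mu(g,h)$ has trivial GNVW index \cite{GNVW}. We fix any such choice.

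Write $\mu=\alpha\beta$, with $\alpha(g,h)$ and $\beta(g,h)$ localized near the left and right half-axes. There are local unitaries $u(g,h,k)$ with
\begin{equation}\label{eq:u}
\Ad_{u(g,h,k)}=\beta(g,h)\,\beta(gh,k)\,\beta(g,hk)^{-1}\ {}^{\trho(g)}\!\beta(h,k)^{-1}.
\end{equation}
The index is the class of the $U(1)$-valued cocycle
\begin{multline}\label{eq:tau}
\tau(g,h,k,l)=u(g,h,k)\cdot{}^{\trho(g)}\!\beta(h,k)\big(u(g,hk,l)\big)\cdot\trho(g)\big(u(h,k,l)\big)\\
\cdot{}^{\trho(g)\trho(h)}\!\beta(k,l)\big(u(g,h,kl)^{-1}\big)\cdot
\eta\big(\alpha(g,h),{}^{\beta(g,h)\trho(gh)}\!\beta(k,l)\big)\\
\cdot\beta(g,h)\big(u(gh,k,l)^{-1}\big).
\end{multline}
Here $\eta(\alpha,\beta)$ is a canonical local unitary implementing the commutator of $\alpha$ and $\beta$. It is covariant under conjugation, it equals $1$ if $\alpha$ fixes every gate of a circuit generating $\beta$, and
\begin{equation}\label{eq:eta}
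\eta(\alpha,\beta\beta')=\eta(\alpha,\beta)\,\beta\big(\eta(\alpha,\beta')\big),\qquad\eta(\alpha,\Ad_b)=\alpha(b)b^{-1}.
\end{equation}

The class of $\tau$ is the pull-back of a Postnikov class \cite{KX,Con}. It is unchanged if $\beta$ and $u$ are chosen differently, or if the $\trho(g)$ are multiplied by circuits localized on the axis. The cochain \eqref{eq:tau} itself is unchanged if we add ancillas with trivial action or conjugate all the data by a QCA.

\subsection{Straightening the domain walls}

Let $\psi$ be invariant and coarsely invertible. Since $H^4(G,U(1))={\rm Hom}(H_4(G,\ZZ),U(1))$, it suffices to prove that $\tau(z)=1$ for each integral 4-cycle $z$. Only finitely many group elements enter \eqref{eq:tau} on $z$, and from now on we consider only these.

Fix a small $\lambda$, and take a sequence of data \eqref{eq:coarse} with $\epsilon\to0$ and $R\to\infty$. The symbol $\approx$ means that the difference tends to zero along this sequence. Put $\ell=\lambda R$. Eventually the ranges and localization widths of all the original data are less than $\ell$. In this section the constants in $O(\ell)$ are absolute. We choose $\lambda$ so small that each of the finitely many lengths denoted $O(\ell)$ is less than $R/10$.

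Call a QCA $\nu$ \emph{quiet} if $\omega_0\circ\nu\approx\omega_0$ in norm on the observables in a square $|x|\le R/2-O(\ell)$. The inverse of a quiet QCA of range $O(\ell)$ is quiet, and so is a product of boundedly many of them. We will also use the following consequence of the fact that $\omega_0$ is a pure product state: a state which is $\approx\omega_0$ on each of finitely many regions is $\approx\omega_0$ on their union. To see this, apply the union bound to the commuting projections onto $\omega_0$ in finite subsets of these regions.

Let $V_0$ consist of the gates of $V$ which meet $|x|\le2R$. It is conjugation by a local unitary, and it has range $O(\ell)$.

\begin{lemma}\label{lem:wall}
After adding finitely many ancillas, there is for each $g$ a finite circuit $\gamma(g)$ of range $O(\ell)$, supported within $O(\ell)$ of the axis, such that $\trho'(g)=V_0\trho(g)V_0^{-1}\gamma(g)$ is quiet.
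\end{lemma}

\begin{proof}
Consider the pure state $\varphi=\omega_0\circ V\trho(g)V^{-1}$ and the widening strip
$$
\Pi=\{x:\ |x_2|\le s\lambda\max(R,|x|)\},
$$
where $s$ is a large absolute constant. Above $\Pi$ we have $\varphi=\omega_0$. Below $\Pi$, the state $\varphi$ agrees with $\omega_0\circ V\rho_0(g)V^{-1}$, which is $\approx\omega_0$ in norm by \eqref{eq:coarse} and the invariance of $\psi$. So $\varphi\approx\omega_0$ on the complement of $\Pi$. By \eqref{eq:pure}, $\varphi\approx\omega_0|_{\Pi^c}\otimes\varphi'$ for a pure state $\varphi'$ on $\Pi$.

Let $|p|\le3R/4$. Remove from $\Pi$ the block $b=\{x\in\Pi:|x_1-p|\le s\ell\}$, and call the two remaining parts $\Pi_-$ and $\Pi_+$. For large $s$, the automorphism $V\trho(g)V^{-1}$ maps observables in $\Pi_-$ and $\Pi_+$ into disjoint regions. Hence $\varphi|_{\Pi_-\Pi_+}$ is exactly a product $\varphi_-\otimes\varphi_+$.

The Hilbert space of $\varphi'$ is $\cH_b\otimes\cH'$, where the algebra of $\Pi_-\Pi_+$ acts irreducibly on $\cH'$. The state $\varphi_-\otimes\varphi_+$ is a factor state, being the restriction of a pure state to a tensor factor. It is close to a normal state on $\cH'$, so it is itself normal there. It follows that $\varphi_\pm$ are of type I and that $\cH'=\cH_-\otimes\cH_+$.

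Approximate the density matrices of $\varphi_\pm$ by ones of finite rank and apply Uhlmann's theorem. We obtain an isometry from $\cH_b$ to a finite-dimensional space $\cK_-\otimes\cK_+$ after which $\varphi'$ is $\approx$ a product of pure states on $\Pi_-\cK_-$ and $\cK_+\Pi_+$. With sufficiently large ancillas in the two halves of $b$, this isometry is a unitary gate on $b$, and $\cK_\pm$ lie on the two sides of the line $x_1=p$.

Do this on disjoint blocks at spacing $O(\ell)$, beginning just to the left of $-R/2$ and ending just to the right of $R/2$. The number of blocks is bounded along the sequence. The resulting state is $\approx$ a product across each cut, so its restriction to each segment between consecutive cuts is $\approx$ a pure state. A second layer of gates, one for each segment, takes these pure states to $\omega_0$.

Let $\gamma(g)$ be the resulting two-layer circuit. Then $\varphi\circ\gamma(g)\approx\omega_0$ on $|x|\le R/2$. On the observables involved here, $V$ may be replaced by $V_0$.
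\end{proof}

The proof needs the whole infinite wall, since it is the purity of $\varphi'$ on a line that allows a single cut. This is why \eqref{eq:coarse} is formulated in the norm of the infinite system.

\begin{lemma}\label{lem:half}
Let $\nu$ be a quiet QCA of range $O(\ell)$, supported within $O(\ell)$ of the axis, with trivial GNVW index. Let $p$ be a point of the axis with $|p|\le R/10$. Then $\nu=\nu_-\nu_+$, where $\nu_\pm$ are quiet, have range $O(\ell)$, and are supported within $O(\ell)$ of the half-axes to the right and left of $p$. Moreover, $\nu_+$ is a circuit whose gates lie in its stated region. The constants do not depend on $p$.
\end{lemma}

\begin{proof}
By \cite{GNVW}, $\nu$ is a two-layer circuit on the strip with gates of diameter $O(\ell)$. Let $\nu_0$ consist of the gates to the right of $p$, and put $\varphi=\omega_0\circ\nu_0$. Outside a square $X$ of side $O(\ell)$ around $p$, the QCA $\nu_0$ agrees with $\nu$ on the right part of the strip and with the identity elsewhere. So $\varphi\approx\omega_0$ on the square $|x|\le R/2-O(\ell)$ with $X$ removed.

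Let $N$ be a ring around $X$ of width greater than twice the range of $\nu_0$, and let $Z$ be the outside of $N$. The state $\varphi$ is pure and is $\approx\omega_0$ on $N$, so its restriction to $XZ$ is $\approx$ a pure state. This restriction is also exactly $\varphi_X\otimes\varphi_Z$. Therefore the largest eigenvalue of $\varphi_X$ tends to 1. Choose a unitary $v$ on $X$ taking the vector of $\omega_0$ to the corresponding eigenvector. Then $\nu_+=\nu_0\Ad_v$ is quiet, and so is $\nu_-=\nu\nu_+^{-1}$.
\end{proof}

\subsection{Trivializing the cocycle}

We compute $\tau(z)$ for the action conjugated by $V_0$, using the quiet truncations $\trho'(g)$ of Lemma \ref{lem:wall}. The corresponding $\mu(g,h)$ are quiet. Lemma \ref{lem:half} with $p=0$ provides quiet $\alpha(g,h)$ and $\beta(g,h)$.

By \eqref{eq:u}, $\Ad_{u(g,h,k)}$ is quiet, and $u(g,h,k)$ is supported within $O(\ell)$ of the origin. Evaluating $\Ad_u$ on the projection onto $\omega_0$ in this support gives $|\omega_0(u)|\approx1$. Let $c(g,h,k)\in U(1)$ be the phase of $\omega_0(u(g,h,k))$.

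Five of the six factors in \eqref{eq:tau} have the form $\nu(u^{\pm1})$, with $\nu$ quiet of range $O(\ell)$. Their expectations in $\omega_0$ are $\approx c^{\pm1}$.

The remaining factor is $\eta(\alpha,\beta')$, where $\alpha$ and $\beta'$ are quiet and are supported within $O(\ell)$ of the left and right half-axes. Apply Lemma \ref{lem:half} to $\beta'$ at a point $p=O(\ell)$ so far to the right that $\alpha$ fixes all the gates of $\nu_+$. Then $\nu_-=\beta'\nu_+^{-1}$ is supported within $O(\ell)$ of the origin, so $\nu_-=\Ad_b$ for a local unitary $b$. Since $\nu_-$ is quiet, $|\omega_0(b)|\approx1$. By \eqref{eq:eta}, $\eta(\alpha,\beta')=\alpha(b)b^{-1}$, and hence
$$
\omega_0\big(\eta(\alpha,\beta')\big)\approx\omega_0(\alpha(b))\,\overline{\omega_0(b)}\approx1 .
$$

Thus the GNS vector of $\omega_0$ is an approximate eigenvector of each of the six factors, and their expectations multiply:
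$$
\tau(g,h,k,l)\approx\frac{c(g,h,k)\,c(g,hk,l)\,c(h,k,l)}{c(g,h,kl)\,c(gh,k,l)} .
$$
The right-hand side is a coboundary, so $\tau(z)\approx1$. But $\tau(z)$ is the same for every member of the sequence, and therefore $\tau(z)=1$. Together with the Appendix, this proves Theorem \ref{th:inv}. Theorem \ref{th:main} follows from Theorems \ref{th:gap} and \ref{th:inv}.

\subsection{An example}

Put a qubit at each vertex of a triangulated square lattice. The product of all $X$ gates and the product of $CCZ$ gates over all triangles generate an action of $\ZZ_2\times\ZZ_2$, whose index was shown in \cite{KX} to be nonzero. Any pure gapped ground state of a finite-range Hamiltonian on these qubits therefore either breaks this symmetry or has $\kappa(\psi)\ge\log2$. The same holds after adding any further spins on which the group acts on-site.

\section{Discussion}

A symmetric gapped state with a nonzero 2d anomaly must carry a definite amount of topological entanglement entropy. The bound does not depend on the group, on the anomaly class, or on the size of the gap. It comes from a property of gapped states which has nothing to do with symmetry: below $\log2$, the imperfection of a recovery map can be removed by giving up a thin margin.

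Several things are not proved here. We expect the threshold in Theorem \ref{th:gap} to be optimal, but showing this requires a rigorous computation of $\kappa$ for a semion state; the toric code gives $\log4$. We have shown that invertibility by a locally generated automorphism implies coarse invertibility, but not the converse. Our entropy is an upper limit over balanced partitions, and we do not show that it converges.

Finally, one expects a nonzero anomaly to forbid a unique gapped ground state on a large torus. Lemma \ref{lem:dec} and the first step of Lemma \ref{lem:bridge} hold whenever $\kappa(\psi)$ is finite. It would be interesting to use them to turn the failure of Lemma \ref{lem:bridge} into a second ground state.

\appendix

\section{Locally generated automorphisms}

A locally generated automorphism \cite{Noether} is the time-one evolution of a Hamiltonian $H(t)=\sum_Xh_X(t)$, where $X$ runs over rectangles and $\|h_X(t)\|\le C_n(1+{\rm diam}X)^{-n}$ for every $n$. A pure state $\psi$ is invertible if $\psi\otimes\psi'=\omega_0\circ\nu$ for some pure state $\psi'$, some pure product state $\omega_0$ and some such automorphism $\nu$. To show that $\psi$ is coarsely invertible, we approximate $\nu$ in norm by three layers of gates, in the manner of \cite{HHKL}.

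Say that $H$ is \emph{concentrated} on a set $\Gamma$ if
$$
\|h_X(t)\|\le C_n\big(1+{\rm diam}X+{\rm dist}(X,\Gamma)\big)^{-n}\quad\text{for every }n .
$$
Suppose $H=H_0+H_1$, with $H_1$ concentrated on $\Gamma$. The evolution of $H$ is the composition of the evolution of $H_0$ and that of $H_1$ in the interaction picture. By the Lieb--Robinson bounds for such interactions \cite{Noether,BTW}, the interaction-picture Hamiltonian is again concentrated on $\Gamma$, with constants depending only on the original ones. Also, dropping terms of total norm $\delta$ changes an evolution by at most $2\delta$ in norm.

Use the tiling of Section \ref{sec:prep}. Let $H_0$ consist of the terms contained in a single tile. Its evolution is the first layer. The remaining Hamiltonian is concentrated on the tile boundaries, and we drop its terms which are not contained in $\Sigma$.

Divide $\Sigma$ into pieces by assigning each site to a nearest edge. The terms contained in a single piece give the second layer. Outside the squares of half-side $\ell_v/10$ around the vertices, distinct pieces are separated by distances of the order of the local tile size. So what remains is concentrated on these squares. We drop its terms which are not contained in some $Q_v$, and the rest gives the third layer.

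Every dropped term has ${\rm diam}X+{\rm dist}(X,\Gamma)$ at least of the order of the local tile size. The dropped terms therefore have total norm $O(\sum_T\ell_T^{-1})$, which tends to zero as $R\to\infty$ by \eqref{eq:sum}. This proves \eqref{eq:coarse}.

\end{document}
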